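\documentclass{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\inter}{\operatorname{int}}

\begin{document}

\title[Coxeter groups with locally $n$-connected boundary]{A classification of Coxeter groups with locally $n$-connected boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Dranishnikov asked for conditions on a Coxeter diagram under which the boundary of the Coxeter group is $n$-connected and locally $n$-connected. We answer this for every $n$ and every Coxeter system of finite rank. The boundary of the Davis complex is locally $n$-connected exactly when each member of an explicit finite list of subcomplexes of the nerve is $n$-connected. In particular, this determines the Coxeter groups whose boundary is an absolute neighborhood retract. The proof uses higher dimensional filters.
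\end{abstract}

\maketitle

\section{Introduction}

This paper determines the Coxeter groups with locally $n$-connected boundary. The boundary of a Coxeter system $(W,S)$ is the visual boundary $\partial\Sigma$ of its Davis complex $\Sigma$. A space is \emph{locally $n$-connected}, or $LC^n$, if each neighborhood $U$ of a point contains a neighborhood $V$ such that spheres of dimension at most $n$ in $V$ contract in $U$. A problem of Dranishnikov, recorded in \cite{Kap}, asks which Coxeter diagrams give a boundary that is $n$-connected and $LC^n$. These are two of the properties in Bestvina's characterization of the Menger compacta \cite{Be}. Our answer is read from the nerve of $(W,S)$.

The main tool is the \emph{filter} of Mihalik, Ruane and Tschantz \cite{MRT}, in the form given to it by Camp and Mihalik \cite{CM}. A filter pushes a path to infinity by attaching a fan of relations at each vertex. The key idea of \cite{CM} is to make each fan avoid the generators that commute with a chosen direction back toward the base point, and to change this direction when the filter starts to drift. We push disks of any dimension in this way. At each vertex we compare the geodesics to two fixed points behind it, and we advance in the direct factor that lags the most. This works for any number of competing directions. Euclidean factors are handled by confining the filter to a tube.

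Earlier work on this question mostly concerns $n=0$ or hyperbolic groups. Obstructions to local connectivity appear in \cite{MR,MRT}. For right-angled groups a sufficient condition is given in \cite{MRT}, and groups without $\mathbb Z^3$ subgroups are classified in \cite{CM}. Filters were adapted to general Coxeter groups by Cordes and Levcovitz \cite{CL}, who study the Morse boundary and ask about the visual boundary; see also \cite{Mu}. One-ended hyperbolic groups have locally connected boundary \cite{BM,Swa}. Barrett \cite{Bar} relates $LC^1$ for such boundaries to complements of points, and Dranishnikov \cite{Dr} obtained partial results on his problem. Connectivity at infinity of Coxeter groups is described in \cite{DM}. It does not suffice for $LC^n$, as Section 5 shows. We know of no earlier characterization for any $n\geq1$. These are the cases we are after, although the proof includes $n=0$.

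Section 2 collects results on walls and reduced words, and Section 3 treats the CAT(0) geometry of $\Sigma$. In Section 4 we build filters and prove the main theorem. To state it, let $L$ be the nerve of $(W,S)$, whose simplices are the nonempty spherical subsets of $S$. For $A\subset S$, let $L(A)$ be the full subcomplex on $A$, and let $A^\perp$ be the set of generators outside $A$ that commute with all of $A$. Call $T\subset S$ \textbf{basic} if it is irreducible and not spherical. A \textbf{test complex} is a complex
\[
L\bigl((S-(\sigma\cup T^\perp))\cup\tau\bigr),
\]
where $T$ is basic, $\sigma\subset T$ is spherical and nonempty, and $\tau\subset T^\perp$ is spherical and possibly empty.

\begin{thm}\label{main}
Suppose $(W,S)$ is a Coxeter system with $S$ finite and $W$ infinite, and let $n\geq0$.
\begin{enumerate}
\item The boundary $\partial\Sigma$ is $LC^n$ iff every test complex is $n$-connected.
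\item Suppose $\partial\Sigma$ is $LC^n$ and no irreducible component of $S$ is spherical. Then $\partial\Sigma$ is $n$-connected iff $L$ is $n$-connected.
\end{enumerate}
\end{thm}

\begin{cor}\label{anr}
The boundary $\partial\Sigma$ is an ANR iff every test complex is contractible.
\end{cor}

\begin{cor}\label{hyp}
If $W$ is infinite, irreducible and word hyperbolic, then $\partial\Sigma$ is $LC^n$ iff $L(S-\sigma)$ is $n$-connected for each nonempty spherical $\sigma$.
\end{cor}

Deleting the spherical components of $S$ does not change $\partial\Sigma$, so item (2) loses no generality. Corollary \ref{anr} follows because a finite dimensional compact metric space is an ANR iff it is $LC^n$ for all $n$. For Corollary \ref{hyp}, note that $T^\perp$ is spherical for every basic $T$ when $W$ is hyperbolic, and that $T=S$ is allowed.

Section 5 contains two examples. The first group is simply connected at infinity, and its boundary is locally connected but not $LC^1$. The second splits over a virtual $\mathbb Z^2$, and its boundary is $LC^1$ but not $LC^2$.

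\section{Preliminaries}

Our references for Coxeter groups are \cite{BB} and \cite{Davis}. The letters $C$ and $c$ denote positive constants that depend only on $(W,S)$ and $n$, and that may change from line to line.

A \textbf{geodesic path} is a geodesic edge path in the Cayley graph. For $o\in W$, write $x\leq_o y$ if $x$ lies on a geodesic path from $o$ to $y$, and set $B_o(x)=\{s\in S:xs\leq_o x\}$. The subscript is dropped when $o=1$. The letters in a reduced word for $w$ form the set $\supp(w)$, and $\ell(w)$ is their number, with multiplicity. The infinite dihedral group is counted as affine. Proper subsets of an affine basic set are spherical.

\begin{rem}\label{facts}
We use the following standard facts.
\begin{enumerate}
\item An edge path is geodesic iff it crosses no wall twice. Each $B_o(x)$ is spherical. A coset of a special subgroup is convex, and each vertex outside it is separated from it by a wall.
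\item (\cite{Deo}; see also \cite{Kr}.) Let $T$ be basic. The normalizer of $W_T$ is $W_{T\cup T^\perp}$. If $wTw^{-1}\subset S$, then $w\in W_{T^\perp}$. Proper special subgroups of $W_T$ have infinite index.
\item Let $\langle\,,\rangle$ be the canonical bilinear form and $\alpha_s$ the simple roots. Distinct walls with roots $\alpha,\beta$ meet iff $|\langle\alpha,\beta\rangle|<1$, and then $\langle\alpha,\beta\rangle$ belongs to a fixed finite set. Only finitely many positive roots have height below a given bound. We give the walls crossed by a geodesic path the roots that are positive with respect to its initial vertex. Two such walls that are disjoint have $\langle\alpha,\beta\rangle\geq1$.
\item (\cite{NR}.) Families of pairwise meeting walls have bounded size. By Ramsey's theorem, a large set of walls contains a large set of pairwise disjoint walls.
\end{enumerate}
\end{rem}

\begin{defn}
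A \textbf{basic parabolic} is a subgroup $P=gW_Tg^{-1}$ with $T$ basic. Set $Z(P)=gW_{T\cup T^\perp}$. By Remark \ref{facts} (2), both $T$ and $Z(P)$ depend only on $P$. The walls of the reflections in $P$ are the \textbf{$P$-walls}. A set of $P$-walls \textbf{spans} if its reflections lie in no proper parabolic subgroup of $P$.
\end{defn}

An edge of $Z(P)$ crosses a $P$-wall iff its label is in $T$. A given vertex lies in $Z(P)$ for fewer than $2^{|S|}$ basic parabolics $P$. The next four lemmas are close in spirit to the results on grids of walls in \cite{Cap} and \cite{CCT}. We prove them directly.

\begin{lemma}\label{outside}
There is a constant $k_0$ with the following property. Let $P$ be a basic parabolic and $M$ a wall that crosses no edge of $Z(P)$. The $P$-walls orthogonal to $M$ do not span, and a geodesic path crosses at most $k_0$ other $P$-walls that meet $M$.
\end{lemma}

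\begin{proof}
Assume $P=W_T$, and let $\beta$ be the positive root of $M$. The $P$-orbit of $\beta$ consists of positive roots. After conjugating by an element of $P$, we may assume $\beta$ has least height in this orbit. Then $f=\langle\,\cdot\,,\beta\rangle$ satisfies $f(\alpha_t)\leq0$ for $t\in T$. So $f\leq0$ on the positive roots of $P$, and $f\geq0$ on the negative ones. If every $f(\alpha_t)$ were zero, the reflection in $M$ would centralize $P$, and $M$ would cross $Z(P)$. Hence the roots of $P$ killed by $f$ are those of a proper special subgroup.

Suppose a geodesic path crosses disjoint $P$-walls with roots $\gamma_0,\gamma_1$, where $f(\gamma_0)=f(\gamma_1)\neq0$. Define $\gamma_i$ for $i\in\mathbb Z$ by
\[
\gamma_{i+1}+\gamma_{i-1}=2\langle\gamma_0,\gamma_1\rangle\gamma_i .
\]
These are the coherently oriented roots of an infinite dihedral subgroup of $P$, so some are positive and some are negative. But $\langle\gamma_0,\gamma_1\rangle\geq1$, so all $f(\gamma_i)$ are nonzero and have the same sign. This is impossible. Thus the crossed $P$-walls with a given nonzero value of $f$ meet pairwise. Now apply Remark \ref{facts} (3) and (4).
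\end{proof}

\begin{defn}
A set of $P$-walls, all crossed by one geodesic path, is \textbf{thick} if it still spans after any $k_0$ of its members are deleted.
\end{defn}

\begin{lemma}\label{stay}
Let $b$ be a vertex of a geodesic path from $p$ to $q$, and suppose the $P$-walls separating $b$ from $q$ form a thick set. If $p\in Z(P)$, or if the $P$-walls separating $b$ from $p$ also form a thick set, then $b\in Z(P)$.
\end{lemma}

\begin{proof}
Otherwise a wall $M$ separates $b$ from $Z(P)$. One of the two halves of the path at $b$ does not cross $M$. If $p\in Z(P)$, it is the half ending at $q$. Each $P$-wall crossed by that half has edges on both sides of $M$, and so meets $M$. This contradicts Lemma \ref{outside}.
\end{proof}

A word is \textbf{$T$-full} if its set of letters is $T$.

\begin{lemma}\label{thick}
There is a constant $k_1$ such that the following hold for each basic parabolic $P=gW_Tg^{-1}$.
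\begin{enumerate}
\item If a geodesic path in $gW_T$ is cut into $T$-full subpaths, then any set of its walls that has members in $k_1$ different subpaths is thick.
\item If $T$ is affine, any $k_1$ of the $P$-walls crossed by a geodesic path form a thick set.
\end{enumerate}
\end{lemma}

\begin{proof}
In (2) the proper parabolic subgroups of $P$ are finite, and the claim is clear. For (1) it is enough to show that sufficiently many walls from different subpaths span. We may assume these walls are pairwise disjoint. Divide them, in the order of the path, into $2k_0+3$ groups of nearly equal size. If some group has a smaller parabolic closure than the whole set, pass to that group and repeat. The rank of the closure drops each time. So we reach $2k_0+3$ consecutive groups, of at least two walls each, with a common parabolic closure $P'\subset P$. The reflections in disjoint walls generate an infinite group and do not commute. Hence $P'$ is basic, say of type $T'$.

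Let $v$ be a subpath that crosses a wall of the middle group. The first $k_0+1$ groups form a thick set of $P'$-walls, and so do the last $k_0+1$. By Lemma \ref{stay}, $v$ lies in $Z(P')$. Hence $T\subset T'\cup T'^\perp$, and $T$ meets $T'$. As $T$ is irreducible, $T\subset T'$, and so $P'=P$.
\end{proof}

\begin{lemma}\label{grid}
There is a constant $k_2$ with the following property. Let $P$ be basic and not affine, and let $\mathcal A$ be a spanning set of $k_1$ $P$-walls. A geodesic path crosses at most $k_2$ $P$-walls that meet every wall of $\mathcal A$.
\end{lemma}

\begin{proof}
If it crosses too many, then by Remark \ref{facts} two disjoint ones have roots $\beta,\beta'$ with $\langle\alpha,\beta\rangle=\langle\alpha,\beta'\rangle$ for all roots $\alpha$ of $\mathcal A$. Say the wall of $\beta$ is crossed first. We study $\eta=\beta'-\beta$, as in \cite{Fu}.

Both $-\beta$ and $\beta'$ are positive with respect to the vertices of $gW_T$ between the two walls. Among these vertices choose one for which $\eta$ has least height, and take it as the identity. Suppose $\langle\eta,\alpha_t\rangle>0$ with $t\in T$. Since $\langle\eta,-\beta\rangle=\langle\eta,\beta'\rangle=1-\langle\beta,\beta'\rangle\leq0$, the root $\alpha_t$ is neither $-\beta$ nor $\beta'$. Then the vertex $t$ is also between the walls and gives a smaller height. So $\langle\eta,\alpha_t\rangle\leq0$ for all $t\in T$.

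The roots of $P$ orthogonal to $\eta$ are therefore those of a special subgroup. They include the roots of $\mathcal A$, so $\eta$ is orthogonal to every $\alpha_t$. An irreducible cosine matrix with a nonzero, nonnegative null vector is affine, a contradiction.
\end{proof}

\begin{defn}\label{settled}
Let $K\geq2$ be an integer. A letter of a reduced word is \textbf{$K$-settled of type $T$} if it belongs to the basic set $T$ and is immediately preceded by a subword $v$ as follows. All letters of $v$ are in $T\cup T^\perp$, and those in $T$ spell a word $mm'$. Here $m$ is a product of $2k_1$ $T$-full words, $m'$ is a product of $K^2$ $T$-full words, and $|m'|\geq K|m|$.
\end{defn}

The following count is modeled on Simon's factorization forests \cite{Si}.

\begin{lemma}\label{words}
A reduced word of length $N$ has at most $C(N/K+K^{2|S|})$ letters that are not $K$-settled.
\end{lemma}

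\begin{proof}
We induct on the size of the support. The components of the support can be treated separately, and a spherical component contributes boundedly many letters. So suppose the support is a basic set $T$. Starting from the left, cut off shortest $T$-full words. Stop after $(2k_1+1)K^2$ of them, or when the remainder is not $T$-full. Each piece has smaller support once its last letter is removed, and so does the remainder in the second case. The induction hypothesis applies to these words.

In the first case, arrange the first $2k_1K^2$ pieces in $K^2$ runs of $2k_1$ consecutive pieces. The shortest run $m$ has $|m|\leq N/K^2$. A letter of the remainder is settled if at least $K|m|$ letters lie between it and $m$. This excludes at most $N/K$ letters. The recursion has depth at most $|S|$, and each word is replaced by at most $CK^2$ words. The bound follows.
\end{proof}

\begin{lemma}\label{descent}
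If $T$ is basic and $\sigma\subset T$ is spherical and nonempty, then infinitely many $x\in W_T$ have $B(x)=\sigma$.
\end{lemma}

\begin{proof}
In the dual of the span of $\{\alpha_t:t\in T\}$, let $\Omega$ be the open orthant of functionals that are negative on $\alpha_t$ for $t\in\sigma$ and positive on $\alpha_t$ for $t\in T-\sigma$. The elements $x$ in question correspond to the chambers of the Tits cone lying in $\Omega$. The longest element of $W_\sigma$ gives one such chamber.

Fix $s\in\sigma$. By Remark \ref{facts} (2), infinitely many positive roots of $W_T$ involve $\alpha_s$. So $\Omega$ contains points that are negative on as many positive roots as we like. Join the known chamber to such a point by a generic segment. The segment passes from chamber to chamber within $\Omega$. Either it meets infinitely many chambers, or it ends in a chamber after crossing arbitrarily many walls.
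\end{proof}

\section{The CAT(0) geometry of the Davis complex}

Give $\Sigma$ its standard CAT(0) metric $d$, with edges of length $1$. Its vertex set is $W$, and it has a cell $x\Sigma_\rho$ for each coset $xW_\rho$ with $\rho$ spherical. Write $|p|=d(1,p)$. The boundary $\partial\Sigma$ is the inverse limit of the spheres about $1$ under radial projection; see \cite{BH}. For $p,q\in\Sigma$ define the \textbf{defect}
\[
\delta_{p,q}(y)=d(p,q)+d(q,y)-d(p,y).
\]

\begin{rem}\label{cat}
We need the following standard properties of $\Sigma$.
\begin{enumerate}
\item On $W$, the metric $d$ is bi-Lipschitz to the word metric. Half-spaces and the subcomplexes $x\Sigma_A$ are convex. The subcomplex on $Z(P)$, which we also call $Z(P)$, is a metric product $\Sigma_T\times\Sigma_{T^\perp}$. We write $y_T$ for the first coordinate of $y$. If $T$ is affine, $\Sigma_T$ is a Euclidean space.
\item If $x,y$ are adjacent vertices, and $p$ is strictly on the same side of their wall as $x$, then $d(p,x)<d(p,y)$.
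\item Any two vertices $x,y$ are joined by a geodesic path within Hausdorff distance $C$ of the segment $[x,y]$. We say this path \textbf{tracks} $[x,y]$.
\item If $\delta_{p,q}(y)\leq\delta\leq N$ and $d(p,y)\leq N$, then $d(q,[p,y])\leq C\sqrt{\delta N}$.
\item If $d(x,y)=1$, then $p\mapsto d(p,y)^2-d(p,x)^2$ is $2$-Lipschitz. This is Reshetnyak's quadrilateral inequality; see \cite{KS}.
\end{enumerate}
\end{rem}

\begin{lemma}\label{bottleneck}
Let $P$ be a basic parabolic of type $T$, let $y\in Z(P)$ and $q$ be vertices, and let $\gamma$ be a geodesic path from $y$ to $q$.
\begin{enumerate}
\item Suppose $T$ is not affine. Let $m$ be an initial subpath of a geodesic path in $yW_T$ that ends at $y$. Suppose $m$ is a product of $2k_1$ $T$-full subpaths, and that every wall of $m$ separates $y$ from $q$. Then $\gamma$ has a vertex $b\in Z(P)$ with $b_T$ within $|m|+C$ of the initial point of $m$.
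\item Suppose $T$ is affine. Let $q_T$ be the vertex of $\Sigma_T$ that is on the same side as $q$ of every $P$-wall. Then $\gamma$ has a vertex $b\in Z(P)$ with $d(b_T,q_T)\leq C$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (2), let $b$ be the first vertex separated from $q$ by at most $k_1$ $P$-walls. Either $b=y$, or Lemmas \ref{thick} and \ref{stay} apply.

For (1), let $b$ be the first vertex by which $\gamma$ has crossed walls from $k_1$ of the subpaths of $m$. Choose a set $\mathcal A_1$ of crossed walls, one from each of these subpaths. Choose a set $\mathcal A_2$ of walls, one from each of the other $k_1$ subpaths. Both sets are thick, and the walls of $\mathcal A_2$ separate $b$ from $q$. So $b\in Z(P)$.

Let $m_0,m_1$ be the end points of $m$, and let $M$ be a $P$-wall separating $b$ from all of $m$. Suppose $M$ separates $b$ from $y$. Then $M$ meets each wall of $\mathcal A_2$, since $y,b,q,m_0$ lie in four different quadrants. Otherwise $M$ separates $m$ from $y$. It then meets each wall of $\mathcal A_1$, as one sees from $y,b,m_0,m_1$. By Lemma \ref{grid} there are at most $2k_2$ such walls $M$. Every other $P$-wall between $b$ and $m_0$ is a wall of $m$.
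\end{proof}

\begin{lemma}\label{tube}
Let $T$ be affine, let $\bar o\neq z$ be vertices of $\Sigma_T$, and let $r\geq C$. Let $\zeta$ be the ray from $z$ in the direction $z-\bar o$. There are a vertex $o$ with $d(o,\bar o)\leq Cr$ and a subcomplex $Q$ of $\Sigma_T$ such that:
\begin{enumerate}
\item $Q$ contains every cell that comes within $r$ of $\zeta$, and $Q$ lies within $Cr$ of $\zeta$;
\item for each vertex $x$ of $Q$ there is a nonempty proper subset $J(x)$ of $T$ such that the cells of $Q$ with $\leq_o$-least vertex $x$ are exactly the cells $x\Sigma_\rho$ with $\rho\subset J(x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose positive roots for the finite linear part of $W_T$ so that $z-\bar o$ is dominant. Let $\omega$ be a strictly dominant vector of length $Cr$, on which each positive root is much larger than $r$. For a point $p$, let $[p]$ be the vertex whose alcove contains $p+s\omega$ for small $s>0$. Order the vertices by declaring $x\preceq y$ if $y$ is on the dominant side of each wall between them. Put
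\[
o=[\bar o-\omega],\qquad a(t)=[\zeta(t)-\omega],\qquad b(t)=[\zeta(t)+\omega].
\]
Both $a$ and $b$ are nondecreasing, and $o\preceq a(0)$. On the vertices above $o$, the orders $\preceq$ and $\leq_o$ agree. Let $Q$ be the union of the cells whose vertices all lie in a single interval $a(t)\preceq x\preceq b(t)$. Then (1) holds.

For a vertex $x$ of $Q$, let $b$ be the largest $b(t)$ with $a(t)\preceq x$. Then $x\preceq b$. The value $b(t)$ changes within a bounded time $t_0$, and $a(t+t_0)\preceq b(t)$. Hence $x\neq b$. Let $J(x)$ be the set of letters that begin a reduced word for $x^{-1}b$. This set is nonempty and spherical, and the cell $x\Sigma_{J(x)}$ lies between $x$ and $b$. Conversely, a cell of $Q$ with least vertex $x$ lies below $b$, so its type is contained in $J(x)$.
\end{proof}

\section{Filters and local $n$-connectivity}

We say that \textbf{condition $(C_n)$} holds if all test complexes are $n$-connected. Each test complex contains the nonempty set $T-\sigma$, so $(C_{-1})$ always holds. Until the last proof of this section, we assume $(C_n)$ for some $n\geq-1$.

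Fix a vertex $o$ and a finite subcomplex $Y$ of $\Sigma$. Let $x$ be a vertex of $Y$ such that no edge of $Y$ at $x$ has its label in $B_o(x)$.

\begin{defn}
A \textbf{rule} at $x$ is a basic set $T$ together with a nonempty spherical set $\sigma\subset T$, such that $B_o(x)\subset\sigma\cup T^\perp$ and no edge of $Y$ at $x$ has its label in $\sigma$. The \textbf{fan} of the rule is the union of the cells $x\Sigma_\rho$ such that $\rho\cap\sigma=\emptyset$ and $x\Sigma_{\rho\cap T^\perp}\subset Y$.
\end{defn}

Thus a fan uses generators of $T^\perp$ only where $Y$ already does. It contains every cell of $Y$ at $x$, and $x$ is the $\leq_o$-least vertex of each of its cells $x\Sigma_\rho$.

Suppose $B_o(x)\subset U\subset S$, and $T$ is a nonspherical component of $U$ that meets $B_o(x)$. Then $T$ and $\sigma=B_o(x)\cap T$ form a rule. We call it the \textbf{standard rule} for $T$.

The next lemma replaces the link-avoiding paths of \cite{MRT,CM}.

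\begin{lemma}\label{fan}
Let $Y^+$ be the union of $Y$ and a fan at $x$, and let $Y'$ be the union of the cells of $Y^+$ that miss $x$. Then $(Y^+,Y')$ is $(n+1)$-connected.
\end{lemma}

\begin{proof}
Put $F=S-(\sigma\cup T^\perp)$. The link of $x$ in $Y^+$ is the union of the test complexes $L(F\cup\tau)$, over those $\tau\subset T^\perp$ with $x\Sigma_\tau\subset Y$. This family is closed under intersection and its members are $n$-connected. So the link is $n$-connected, by van Kampen's theorem and the Mayer--Vietoris sequence. Up to homotopy, $Y^+$ is obtained from $Y'$ by coning off this link.
\end{proof}

\begin{defn}
Take as \textbf{height} either the word distance or the CAT(0) distance from $o$, and fix a number $\Theta$. Choose a lowest vertex $x$ of $Y$ and a rule at $x$, and replace $Y$ by $Y'$. Repeat until all vertices have height at least $\Theta$. The union of the complexes $Y^+$ that occur is a \textbf{filter} on $Y$. The last complex $Y'$ is its \textbf{top}.
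\end{defn}

By Remark \ref{cat} (2), a lowest vertex has no edge of $Y$ labeled in $B_o(x)$, and the new vertices are higher than $x$. So the process ends. By Lemma \ref{fan}, a map of a polyhedron of dimension at most $n+1$ into $Y$ is homotopic in the filter to a map into the top. The homotopy can be kept fixed on a subpolyhedron that is carried by cells whose vertices have height at least $\Theta$.

\begin{lemma}\label{lineage}
Each vertex of a filter is the end of a geodesic path that starts at a vertex of $Y$ and increases in the order $\leq_o$. This path is a concatenation of \textbf{steps} of length at most $C$, with the following property. A step that starts at $y$ comes from a rule $(T,\sigma)$ at a vertex $x\leq_o y$ with $d(x,y)\leq C$. For each initial subword of the step, each component of its support contains a letter outside $T^\perp$.
\end{lemma}

\begin{proof}
A new vertex has the form $xw_1w_2$. Here $w_1w_2\in W_\rho$, $w_1\in W_\tau$ for $\tau=\rho\cap T^\perp$, and $w_2$ is shortest in $W_\tau w_2$. The vertex $y=xw_1$ was already present. Take a reduced word for $w_2$ as the step. No reduced word for $w_2$ begins with a letter of $\tau$, and the last assertion follows.
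\end{proof}

We call such a path a \textbf{lineage}. The next result is the heart of the proof. For $R\leq|z_0|\leq2R$, set
\[
V_R(z_0,\epsilon,\mu)=\{y\in\Sigma:\ |y|\geq\mu R,\ d(z_0,[1,y])\leq\epsilon R\}.
\]

\begin{prop}\label{steer}
There are $a,\epsilon_0>0$ with the following property. Suppose $\epsilon\leq\epsilon_0$, $R\geq1/\epsilon$, $5\leq\mu\leq n+6$ and $0\leq j\leq n+1$. Then every map $S^{j-1}\to V_R(z_0,\epsilon,\mu)$ extends to a map $D^j\to V_R(z_0,\epsilon^a,\mu-1)$.
\end{prop}

\begin{proof}
After a radial homotopy, the given sphere lies at distance $\mu R$ from $1$. Cone it to $z_0$ by geodesics, and let $Y$ be the smallest subcomplex containing the resulting disk. If $j=0$, let $Y$ be a vertex nearest to $z_0$. Then $\delta_{1,z_0}\leq C\epsilon R$ on $Y$. We build a filter on $Y$ on which the defect stays small. Throughout, $\epsilon_0$ is as small as needed.

\smallskip
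\noindent\textbf{Two reference points.}
Let $h=2^{|S|}$. Define $e_0<\dots<e_{h+1}=1/10$ by $e_{i+1}=15|S|e_i$, and put $\lambda_i=\lceil R\epsilon^{e_i}\rceil$. Let $\pi_0$ be the last $\lambda_0$ edges of a path tracking the segment from $1$ to a vertex nearest $z_0$.

Suppose $\pi_i$ crosses more than $2\lambda_{i+1}$ walls of an affine basic parabolic $P$, and $\pi_i\not\subset Z(P)$. By Lemmas \ref{stay} and \ref{thick}, it has a subpath $\pi_{i+1}\subset Z(P)$ of length $\lambda_{i+1}$. This can happen at most $h$ times. Let $\pi_i$ be the last path, running from $\bar o$ to $z$, and put
\[
e=e_i,\qquad \lambda=\lambda_i,\qquad r=\lambda_{i+1},\qquad K=\lceil\epsilon^{-6e}\rceil .
\]
These choices give
\begin{equation}\label{scales}
RK^{-1/2}+rK^{2|S|}\leq CR\epsilon^{3e},\qquad \sqrt\epsilon\,R^2/\lambda\ll r,\qquad Kr\ll\lambda .
\end{equation}
The vertices $\bar o$ and $z$ lie, in this order, within $C$ of $[1,z_0]$. So $\delta_{\bar o,z}\leq C\epsilon R$ on $Y$.

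Call an affine basic parabolic $P$ \textbf{old} if more than $2r$ $P$-walls separate $\bar o$ from $z$. Then $\bar o,z\in Z(P)$, and the type of $P$ is a component of $\supp(\bar o^{-1}z)$. Hence distinct old parabolics commute.

Let $P$ be old, of type $T$, and let $y\in Y\cap Z(P)$. By Remark \ref{cat} (4), $z$ is within $C\sqrt\epsilon R$ of $[\bar o,y]$. Project to the Euclidean factor. We find that $y_T$ is within $C\sqrt\epsilon R^2/\lambda\leq r$ of the ray from $z_T$ in the direction $z_T-\bar o_T$. Apply Lemma \ref{tube} in the factor of each old parabolic. This moves $\bar o$ by at most $Cr$, to a vertex $o$ that lies in each old $Z(P)$. It also gives subcomplexes $Q_P$ such that
\begin{equation}\label{intube}
Y\cap Z(P)\subset Q_P\times\Sigma_{T^\perp}\quad\text{for each old }P .
\end{equation}
On $Y$ we now have $\delta_{o,z}\leq Cr$ and $d(o,\cdot)\geq c\lambda$.

\smallskip
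\noindent\textbf{The rule.}
Use the height $d(o,\cdot)$, and let $\Theta=d(o,z)+(\mu-\frac12)R-|z|$. The cells that carry the given sphere lie above $\Theta$.

Let $x$ be a lowest vertex. On a path tracking $[x,o]$, choose a vertex $x^o$ within $C$ of the point of $[x,o]$ at distance $K$ from $x$. Choose $x^z$ in the same way, taking $x^z=z$ if $d(x,z)<K$. Let $U_1,U_2,\dots$ be the components of
\[
U=B_o(x)\cup\supp(x^{-1}x^o)\cup\supp(x^{-1}x^z).
\]
In the product $x\Sigma_U=\prod\Sigma_{U_k}$, let $Ku_k$ and $Ku_k'$ be the distances from $x$ to $x^o$ and to $x^z$ in the $k$th factor. Then $\sum u_k^2=1+O(1/K)$. If $U_k$ is spherical or misses $B_o(x)$, then $u_k=O(1/K)$. So there are other components. Among them, let $T_x$ be one that maximizes $u_k-u_k'$.

Use the standard rule for $T_x$, with one exception. If $x\in Z(P)$ for an old $P$ of type $T_x$, take $\sigma=T_x-J(x_{T_x})$, with $J$ as in Lemma \ref{tube}. By \eqref{intube}, this is a rule.

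Property \eqref{intube} persists. Let $P$ be old, of type $T$. If $x\notin Z(P)$, the fan misses $Z(P)$, because $Z(P)$ is convex and contains $o$. If $x\in Z(P)$, then $U\subset T\cup T^\perp$. So either $T_x=T$, and Lemma \ref{tube} (2) applies, or $T\subset T_x^\perp$, and the fan projects to cells of $\Sigma_T$ that are already used.

Now let $\gamma$ be a lineage, starting at $y_0\in Y$. Its length is at most $CR$. For a vertex $y$ of $\gamma$, let $y^o$ and $y^z$ be the points at distance $K$ from $y$ on $[y,o]$ and $[y,z]$.

\medskip
\noindent\textbf{Claim 1:} With at most $C(R/K+rK^{2|S|})$ exceptions, each edge of $\gamma$ has the following properties. Let $y$ be its initial vertex and $x$ the vertex whose rule produced its step. There is a basic parabolic $P$, whose type $T$ contains the label of the edge, such that:
\begin{enumerate}
\item[(i)] $x,y\in Z(P)$, $U\subset T\cup T^\perp$, $T_x\subset T$ and $d(x,z)\geq K$;
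\item[(ii)] $y^o$ and $y^z$ are within $C$ of points of $Z(P)$ whose $T$-coordinates lie on one geodesic $\alpha$ issuing from $y_T$.
\end{enumerate}
\medskip

Let $\mathcal W$ be the set of walls separating $z$ from both $o$ and $y_0$. These walls separate $z$ from $[o,y_0]$, and $d(z,[o,y_0])\leq C\sqrt\epsilon R+Cr$. So $|\mathcal W|\leq Cr$. Delete from $\gamma$ the edges whose walls are in $\mathcal W$. Every remaining edge leads away from both $o$ and $z$. Apply Lemma \ref{words} to each of the remaining subpaths. Up to the allowed number of exceptions, we may assume our edge is $K$-settled, say of type $T$. Put $P=yW_Ty^{-1}$. The walls of the word $mm'$ of Definition \ref{settled} are $P$-walls that separate $y$ from $o$ and from $z$. In particular $d(x,z)\geq K$.

A vertex within $CK$ of $y$ is separated from $o$ and $z$ by all but $CK$ of these walls, and hence by a thick set. Lemma \ref{stay} now gives $x\in Z(P)$. Applied to geodesic paths from $x$, it shows that $x^o$, $x^z$ and the vertices $xs$ with $s\in B_o(x)$ lie in $Z(P)$. So $U\subset T\cup T^\perp$. The part of the step up to and including our edge has support in $T\cup T^\perp$ and contains a letter of $T$. By Lemma \ref{lineage}, $T\not\subset T_x^\perp$. As $T_x$ is irreducible, $T_x\subset T$. This proves (i). For (ii) there are three cases.

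\emph{$T$ is not affine.} Let $m_0$ be the initial point of $m$ in $\Sigma_T$, and let $\alpha=[y_T,m_0]$. This segment has length at least $cK\max\{|m|,K\}$. By Lemma \ref{bottleneck} (1), each of $[y,o]$ and $[y,z]$ passes within $C$ of a vertex of $Z(P)$ whose $T$-coordinate is within $|m|+C$ of $m_0$. Convexity of the metric gives (ii).

\emph{$P$ is old.} Discard the at most $CKr$ edges with $d(y,z)<Kr$. Let $\alpha$ be the ray from $y_T$ in the direction $\bar o_T-z_T$. By \eqref{intube}, both $o_T$ and $z_T$ are within $Cr$ of $\alpha$. Since $o,z\in Z(P)$ are at distance at least $Kr$ from $y$, (ii) follows.

\emph{$P$ is affine but not old.} Let $n_P\leq Cr$ be the number of $P$-walls separating $o$ from $z$. Suppose that $n_P\leq K$, or that $\gamma$ has already crossed $Kn_P$ $P$-walls. Then $\alpha=[y_T,o_T]$ has length at least $cK\max\{n_P,K\}$, and $d(o_T,z_T)\leq Cn_P$. So (ii) follows from Lemma \ref{bottleneck} (2), as in the first case.

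The edges still to be discarded number at most $K\sum n_P$. The sum is over the affine $P$ that are not old, have $n_P>K$, and have $Z(P)\cap\gamma\neq\emptyset$. Those with $y_0\in Z(P)$ contribute at most $Cr$ to the sum. Suppose $y_0\notin Z(P)$. By Lemma \ref{stay}, fewer than $k_1$ $P$-walls separate $o$ from $y_0$. So all but $k_1$ of the $n_P$ walls are in $\mathcal W$. By the same lemma, a fixed geodesic path from $o$ to $z$ crosses all but $2k_1$ of them along edges of $Z(P)$. An edge lies in fewer than $h$ of the sets $Z(P)$. Hence $\sum(n_P-3k_1)\leq h|\mathcal W|$ for these $P$. Thus $\sum n_P\leq Cr$, and Claim 1 is proved.

\medskip
\noindent\textbf{Claim 2:} Along an edge satisfying (i) and (ii), $\delta_{o,z}$ increases by at most $CK^{-1/2}$.
\medskip

Let $\alpha(t)$ and $\alpha(t')$ be the $T$-coordinates in (ii) for $y^o$ and $y^z$. They are within $C$ of $x^o_T$ and $x^z_T$. We first show that
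\begin{equation}\label{lag}
t'\leq t+C\sqrt K .
\end{equation}
Suppose $t'>t$. Then $x^o_T$ is within $C$ of $[x_T,x^z_T]$. Since $T_x\subset T$, we may project to the factor of $T_x$, and we get $u_k-u_k'\leq C/K$ for $U_k=T_x$. By the choice of $T_x$, this holds for every $k$. Also $\sum u_k'^2=1+O(1/K)$. Hence
\[
\sum(u_k-u_k')^2=\sum u_k'^2-\sum u_k^2+2\sum u_k(u_k-u_k')\leq C/K .
\]
Up to bounded error, $t$ and $t'$ are $K$ times the norms of the vectors $(u_k)$ and $(u_k')$, restricted to the components $U_k\subset T$. This gives \eqref{lag}.

Let $y_+$ be the terminal vertex of the edge, and put $\psi(p)=d(p,y_+)^2-d(p,y)^2$. This function is $2$-Lipschitz. On $Z(P)$ it depends only on the $T$-coordinate. By the CAT(0) inequality, $\psi\circ\alpha$ is convex, and its value at $0$ is $1$. By Remark \ref{cat} (2), $\psi(y^o)\geq0$. If $t'\leq t$, convexity gives $\psi(y^z)\leq\psi(y^o)+C$. If $t'>t$, then \eqref{lag} gives $\psi(y^z)\leq\psi(y^o)+C\sqrt K$.

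Let $q$ be the point of $[y_+,o]$ at distance $K$ from $y_+$. Then $d(q,y^o)\leq C$. The triangle inequality gives
\begin{align*}
d(z,y_+)-d(z,y)&\leq d(y^z,y_+)-d(y^z,y)=\frac{\psi(y^z)}{2K}+O(1/K),\\
d(o,y_+)-d(o,y)&\geq d(q,y_+)-d(q,y)=\frac{\psi(y^o)}{2K}+O(1/K).
\end{align*}
Claim 2 follows.

\medskip
Along any edge the defect increases by at most $2$. So the two claims and \eqref{scales} give $\delta_{o,z}\leq CR\epsilon^{3e}$ on the whole filter. The same bound then holds for $\delta_{\bar o,z}$. The function $d(y,\cdot)$ is convex along $[z,1]$, and $\bar o$ is within $C$ of this segment. Therefore
\[
\delta_{1,z}(y)\leq C\,\frac R\lambda\,R\epsilon^{3e}\leq CR\epsilon^{2e}.
\]
By Remark \ref{cat} (4), $d(z,[1,y])\leq CR\epsilon^e$. Also $d(z,z_0)\leq C\lambda_0$. At a vertex $y$ of the top we have $d(z,y)\geq(\mu-\frac12)R-|z|$, and so $|y|\geq(\mu-\frac12)R-CR\epsilon^{2e}$. With $a=e_0/2$, the top lies in $V_R(z_0,\epsilon^a,\mu-1)$. The disk can be moved into the top while its boundary stays fixed.
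\end{proof}

\begin{lemma}\label{lift}
There is $c_0>0$ such that the following holds for all large $R$. Let $\Delta$ be a compact polyhedron of dimension at most $n+1$, with a subpolyhedron $\Delta_0$. Let $f:\Delta\to\Sigma$ and $\phi:\Delta_0\to\partial\Sigma$ be maps such that $R\leq|f|\leq2R$, and such that $f(p)$ lies on the ray from $1$ to $\phi(p)$ for $p\in\Delta_0$. Then $\phi$ extends to a map $\Phi:\Delta\to\partial\Sigma$ such that the ray to $\Phi(p)$ passes within $R^{1-c_0}$ of $f(p)$ for all $p$.
\end{lemma}

\begin{proof}
Triangulate $\Delta$ so that the images of the simplices have diameter at most $1$. For $p\in\Delta_0$, let $g(p)$ be the point at distance $(n+6)R$ on the ray to $\phi(p)$. Extend $g$ over the skeleta in turn, using Proposition \ref{steer}. We may arrange that a $k$-simplex with a vertex $v$ is sent into
\[
V_R\bigl(f(v),\,R^{-(a/2)^{k+1}},\,n+5-k\bigr).
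\]
Project $g$ radially to a map $f_1$ into the sphere of radius $4R$. Then $[1,f_1(p)]$ passes within $R^{1-c}$ of $f(p)$, and $f_1$ is compatible with $\phi$.

Repeat this with $f_1$ and $4R$, and so on. We obtain maps $f_i$ into the spheres of radius $4^iR$, such that $[1,f_{i+1}(p)]$ passes within $(4^iR)^{1-c}$ of $f_i(p)$. Radial projection to a sphere of radius $s$ reduces this error to at most $Cs(4^iR)^{-c}$. These errors are summable. So the projections of the $f_i$ to each fixed sphere converge uniformly, and their limits define $\Phi$.
\end{proof}

\begin{thm}\label{suff}
If $(C_n)$ holds, then $\partial\Sigma$ is $LC^n$. If also no component of $S$ is spherical, then $\partial\Sigma$ is $n$-connected iff $L$ is.
\end{thm}

\begin{proof}
Let $\xi\in\partial\Sigma$, let $R$ be large, and let $z_0$ be the point at distance $R$ on the ray to $\xi$. The rays that pass within $1$ of $z_0$ form a neighborhood of $\xi$. Let $\phi$ map $S^{j-1}$ into this neighborhood, where $j\leq n+1$. Its projection to radius $5R$ lies in $V_R(z_0,1/R,5)$, and so bounds a disk in $V_R(z_0,R^{-a},4)$. Project this disk to radius $4R$ and apply Lemma \ref{lift}. We get an extension of $\phi$ over $D^j$ whose rays all pass within $R^{1-c}$ of $z_0$. For large $R$, such rays lie in any prescribed neighborhood of $\xi$. So $\partial\Sigma$ is $LC^n$.

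Now suppose no component of $S$ is spherical. The space $\Sigma-\{1\}$ is homotopy equivalent to $L$, and it deformation retracts to the union of the cells that miss $1$. With $o=1$ and $U=S$, there is a standard rule at every $x\neq1$. So filters push maps of dimension at most $n+1$ out of any ball, within $\Sigma-\{1\}$.

Suppose $L$ is $n$-connected, and let $\phi:S^j\to\partial\Sigma$ with $j\leq n$. The projection of $\phi$ to radius $2R$ bounds a disk in $\Sigma-\{1\}$, and hence one outside the ball of radius $R$. Project this disk to radius $R$ and apply Lemma \ref{lift}. Then $\phi$ is null-homotopic.

Conversely, a map $S^j\to\Sigma-\{1\}$ is homotopic to a map $f$ into the sphere of radius $R$. Lemma \ref{lift} gives a map $\Phi:S^j\to\partial\Sigma$ whose projection to that sphere is within $2R^{1-c_0}$ of $f$. The two are homotopic in $\Sigma-\{1\}$ along geodesics. If $\partial\Sigma$ is $n$-connected, $f$ is therefore null-homotopic.
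\end{proof}

It remains to prove that the condition is necessary. Let $X$ be the Davis chamber, that is, the closed dual cell of the vertex $1$. Let $X^A$ be the union of its mirrors with labels in $A$. Recall that $X$ is a cone and $X^A\simeq L(A)$; see \cite{Davis}.

\begin{thm}\label{nec}
If $\partial\Sigma$ is $LC^n$, then $(C_n)$ holds.
\end{thm}

\begin{proof}
Otherwise there is $j$ with $0\leq j\leq n$ such that $(C_{j-1})$ holds and $(C_j)$ fails. Filters and Lemma \ref{lift} are then available for polyhedra of dimension $j$. Choose a test complex $L(F\cup\tau)$ that is not $j$-connected, with $\tau$ minimal. Here $D=T^\perp$ and $F=S-(\sigma\cup D)$.

Either $\widetilde H_j(L(F\cup\tau))\neq0$, or else $j=1$ and $\tau=\emptyset$. For $j\neq1$ this follows from the Hurewicz theorem. Suppose $j=1$ and $\tau\neq\emptyset$. The union of the $L(F\cup\tau')$ with $\tau'\subsetneq\tau$ is simply connected, and $L(F\cup\tau)$ is the union of this complex with the star of $\tau$. So its fundamental group is free and nontrivial, and $H_1\neq0$.

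By Lemma \ref{descent}, there is a sequence of elements $x\in W_T$ with $B(x)=\sigma$ that converges to a point $\xi\in\partial\Sigma_T$. Note that $\xi\notin\partial\Sigma_D$. Fix such an $x$ with $R=|x|$ large. Let
\[
N=xW_{\sigma\cup(D-\tau)}X .
\]
This set is convex and lies within a finite distance of $\Sigma_D$. Its frontier $\partial N$ consists of the mirrors with labels in $F\cup\tau$. Folding onto $X$ gives a map $(N,\partial N)\to(X,X^{F\cup\tau})$.

\smallskip
\noindent\textbf{A cycle that links $N$.}
Let $X'=X\cap\Sigma_{F\cup\tau}$. In the homological case, choose a relative cycle $\kappa$ in $X'$ that is nonzero in $H_{j+1}(X,X^{F\cup\tau})$. As in Davis's computation of homology \cite{Davis}, form the chain
\[
\sum_{w\in W_\tau}(-1)^{\ell(w)}\,xw\kappa .
\]
The parts of its boundary in the $\tau$-mirrors cancel, so its boundary lies in $xW_\tau X^F$. Excision and folding send the class of this chain in $H_{j+1}(\Sigma,\Sigma-\inter N)$ to $\kappa$. As $\Sigma$ is contractible, its boundary is a $j$-cycle that does not bound in $\Sigma-\inter N$.

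In the other case, take an essential loop in $x(X'\cap X^F)$. It is essential in $\Sigma-\inter N$, since nearest point projection to $N$, followed by folding, maps this space to $X^F$.

In either case we have a map $f$ of a $j$-dimensional polyhedron, carrying a cycle or loop that is essential in $\Sigma-\inter N$. Its image lies in $x\Sigma_{F\cup\tau}$, and in chambers whose vertices are outside $xW_\tau$. In a cell, the faces that miss a given proper face form a contractible complex. So we may push $f$, cell by cell and within those chambers, into a finite subcomplex $Y$ of $x\Sigma_{F\cup\tau}$ that misses $xW_\tau$ and lies within $C$ of $x$.

Each vertex $y$ of $Y$ satisfies $y\geq x$ and $y\notin xW_{\sigma\cup D}$. By convexity the same is true of every vertex above $y$. Thus any filter on $Y$, with $o=1$, misses $N$.

\smallskip
\noindent\textbf{Pushing away from $N$.}
For a vertex $y\geq x$, let $y'$ be the shortest element of $W_Dy$, and let
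\[
D(y)=\{s\in S:ysy^{-1}\in W_D\}.
\]
We use Deodhar's lemma: if $s\in D(y)$ then $y'sy'^{-1}\in D$, and otherwise $y's$ is shortest in $W_Dy's$. It follows that
\[
B(y')\subset B(y)\subset B(y')\cup D(y).
\]
Let $T_y$ be the component of $T\cup\supp(y')\cup D(y)$ that contains $T$. Since $y\geq x$, the support of $y'$ meets $T$, and so $T_y$ meets $B(y)$. Build a filter on $Y$ with the standard rules for the sets $T_y$. Use word length as height, and let $\Theta=\ell(x)+R^{1-c_0/2}$.

Let $J$ be a nonspherical component of $D(y)$. By Remark \ref{facts} (2), $J\subset D$ and $y'\in W_{J^\perp}$. Hence $J\subset T_y^\perp$. If $x\leq v\leq y$, then $\supp(v')\subset\supp(y')$, because passing to shortest coset representatives preserves the Bruhat order. So $J$ lies in a nonspherical component of $D(v)$, and $J\subset T_v^\perp$ as well.

Consider consecutive steps of a lineage that start at $y$ and cross only walls of reflections in $W_D$. Along them $y'$ is constant, and all labels are in $D(y)$. By Lemma \ref{lineage} and the last paragraph, the labels lie in the spherical components of $D(y)$. So there are boundedly many such steps in a row.

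It follows that a lineage ending in the top crosses at least $cR^{1-c_0/2}$ walls whose reflections are not in $W_D$. All but boundedly many of these miss $xW_{\sigma\cup D}$. Move $f$ into the top. Then each point $f(p)$ is within $CR^{1-c_0/2}$ of $x$, and it is separated from both $1$ and $N$ by at least $cR^{1-c_0/2}$ walls.

\smallskip
\noindent\textbf{The contradiction.}
Lemma \ref{lift} gives a map $\Phi$ into $\partial\Sigma$ such that the ray to $\Phi(p)$ passes within $CR^{1-c_0}$ of $f(p)$. Move $f(p)$ to the nearest point of this ray, and then outward along the ray. The first move crosses at most $CR^{1-c_0}$ walls. So some wall separates the whole track from $1$ and $N$. Therefore the projection of $\Phi$ to any large sphere carries a cycle or loop that is essential in $\Sigma-\inter N$.

As $x\to\xi$, the image of $\Phi$ converges to $\xi$. In an $LC^n$ compactum, small loops (if $n\geq1$) and small singular cycles of dimension at most $n$ bound in small sets. So for large $R$, the cycle or loop carried by $\Phi$ bounds in a compact subset of $\partial\Sigma-\partial\Sigma_D$. The projection of this compact set to a large sphere misses $N$. This is a contradiction.
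\end{proof}

Theorems \ref{suff} and \ref{nec} together prove Theorem \ref{main}.

\section{Two examples}

A test complex is a deformation retract of the complement in $L$ of $L(\sigma\cup(T^\perp-\tau))$. Since $\sigma$ is a nonempty simplex joined to all of $T^\perp$, this removed subcomplex is a cone. Both examples are right-angled, so it is enough to describe the flag complex $L$.

For the first, let $H$ be a flag triangulation of the Poincar\'e homology sphere, with vertices $a,b$ at distance at least $3$. Suspend $H$ with poles $s$ and $t$. Then subdivide one edge $sq$, where $q\neq a,b$. The result $L$ is a flag complex, and $W$ is irreducible. The complex $L$ is simply connected, and so is the complement of each simplex. So $W$ is simply connected at infinity \cite{DM}.

As $L$ is a homology manifold with the homology of $S^4$, Alexander duality shows that all test complexes are acyclic. Hence $\partial\Sigma$ is locally connected. Now take $T=\{a,b\}$, $\sigma=\{a\}$ and $\tau=\emptyset$. Then $T^\perp=\{s,t\}$, and the test complex is homotopy equivalent to $H$ with a point removed. So $\partial\Sigma$ is not $LC^1$. This is the phenomenon behind the examples of Davis and Januszkiewicz \cite{DJ}.

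For the second example, let $L_1$ and $L_2$ be flag triangulations of $S^3$ in which each vertex lies in at most one induced square, and in which some induced square is knotted. These exist by \cite{DJL}. Glue them along their knotted squares, and call the common square $\Box$. Then $W$ splits over the virtually $\mathbb Z^2$ subgroup $W_\Box$. No vertex is joined to all of $\Box$, since $\Box$ is knotted. So two opposite vertices of $\Box$ have no common neighbors outside $\Box$.

Let $E$ be a removed cone. If $E$ contains two opposite vertices of $\Box$, then both are in $T^\perp$, and $T$ is the other opposite pair. Hence $E\cap\Box$ is empty, a simplex, or a path with three vertices. If $\sigma$ meets $L_i$, then $E\cap L_i$ is a cone. Otherwise $E\cap L_i=E\cap\Box$. Thus each $L_i-E$ is contractible or a $3$-sphere, and $\Box-E$ is nonempty and connected. All test complexes are simply connected, and so is $L$. By Theorem \ref{main}, $\partial\Sigma$ is simply connected and $LC^1$.

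Finally, choose vertices $v_i\in L_i-\Box$, and let $T=\{v_1,v_2\}$. Then $T^\perp$ is spherical. With $\sigma=\{v_1\}$ and $\tau=T^\perp$, the test complex is homotopy equivalent to a ball and a $3$-sphere glued along a circle. It has $H_2=\mathbb Z$, so $\partial\Sigma$ is not $LC^2$.

\section{A final comment}

Suppose $L$ has dimension $n+1$, no component of $S$ is spherical, and $L$ and all test complexes are $n$-connected. Then $\partial\Sigma$ is an $n$-connected, $LC^n$ compactum of dimension at most $n+1$. By \cite{Be}, it is the Menger compactum of dimension $n+1$ iff it has the disjoint $(n+1)$-disks property. We do not characterize that last property in terms of $L$. Our proof also uses the walls and product regions of the Davis complex, and we do not know whether Theorem \ref{main} holds for every CAT(0) space on which $W$ acts geometrically.

\end{document}
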